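\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\lm}{\lambda}
\newcommand{\npar}{\nu_{\parallel}}
\newcommand{\nper}{\nu_{\perp}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Contact Type Energy Levels below the Ma\~n\'e Critical Value}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract:} The contact type conjecture predicts that the energy levels of an exact magnetic flow below the Ma\~n\'e critical value are never of contact type. We show that it fails on every closed Riemannian manifold of dimension at least three. For any given metric there is a non-zero exact magnetic field, supported in any given ball, all of whose low energy levels are of restricted contact type. On every closed manifold of dimension at least five, the metric and the field can be chosen so that the critical level is the only one that is not of contact type. The proof constructs a dilation that scales magnetic flux faster than it scales the length of trajectories.

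\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold and $\theta$ a $1$-form on $M$. A curve $\gamma$ then has a length $\ell(\gamma)$ and an unrelated ``area'' $\mA(\gamma):=\int_\gamma\theta$. The curves that are critical for length at fixed area are the trajectories of a charged particle in the magnetic field $\sigma:=d\theta$. They are governed by the Hamiltonian
\[
H(x,p)=\tfrac12|p+\theta_x|^2\quad\mbox{on}\;T^*M .
\]
Let $\Theta$ be the tautological $1$-form of $T^*M$. For $\kappa>0$ the level $\Sigma_\kappa:=\{H=\kappa\}$ is of {\em contact type} if it carries a contact form whose differential is the restriction of $d\Theta$. It is of {\em restricted contact type} if this form extends to a primitive of $d\Theta$ on $T^*M$. On such levels the motion is a Reeb flow up to a change of time, so that the methods of contact topology apply.

Which levels are of contact type is expected to be decided by Ma\~n\'e's critical values $c_u\leq c_0$. Here $c_u$ is the least $\kappa$ such that
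\begin{equation}
\int_0^T\Big(\tfrac12|\gamma'|^2-\theta(\gamma')+\kappa\Big)\,dt\geq0\label{action}
\end{equation}
for all contractible closed curves of any period $T$, and $c_0$ is defined in the same way with null-homologous curves. Both are positive unless $\sigma\equiv0$. Levels above $c_0$ are of restricted contact type \cite{CIPP}. If $M$ is not the $2$-torus, levels with $c_u<\kappa\leq c_0$ are not of contact type \cite{C}. The remaining range is the subject of the following problem, see \cite{CMP,MP,Ab,DMS}.

\vskip.1in
\noindent{\bf Contact type conjecture.} {\em If $M$ is not the $2$-torus, no level $\Sigma_\kappa$ with $0<\kappa<c_u$ is of contact type.}
\vskip.1in

Contreras, Macarini and Paternain \cite{CMP} proved this for oriented surfaces, using closed orbits of negative action of the kind first found by Taimanov \cite{Ta}. In higher dimensions, Cieliebak, Frauenfelder and Paternain \cite{CFP} examined several homogeneous examples. More recently, Deschamps, Maier and Stalljohann \cite{DMS} verified the conjecture for an infinite-dimensional class of systems on any closed manifold. To our knowledge it has remained open in every dimension $n\geq3$.

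Our main result, Theorem \ref{main}, shows that the conjecture is false in all these dimensions, and that no hypothesis on the manifold or the metric can repair it. For {\em every} closed Riemannian manifold of dimension $n\geq3$ we find a non-closed $\theta$, supported in a prescribed ball, such that all sufficiently low levels are of restricted contact type. If the metric may also be chosen, the failure can extend over the whole range of energies. By Theorem \ref{alllevels}, every closed manifold of dimension $n\geq5$ carries a system for which all levels other than $\Sigma_{c_u}$ are of restricted contact type. Theorem \ref{solthm} gives such examples in dimensions three and four as well.

There is a parallel with the treatment of a degenerate isoperimetric problem by Dadok and Sternberg \cite{DS}, which continues \cite{ABCDS}. They record area as an additional coordinate and compute the length needed per unit of vertical displacement, using a calibration in a homogeneous model. They then compare this rate with the Lagrange multiplier, viewed as the derivative of length with respect to area. In our setting the vertical rate is $1/\sqrt{2c_u}$ and the multiplier is $\lm=1/\sqrt{2\kappa}$. The known obstruction to contact type is a null-homologous orbit with $\ell\leq\lm\mA$. The homogeneous model of \cite{DS} is a borderline case: its dilations scale length and area at the same rate, so that $\ell=\lm\mA$ on closed critical curves. We construct magnetic fields with a dilation that scales area faster than it scales the length of trajectories.

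Several ingredients are borrowed. The relation between magnetic trajectories and Carnot-Carath\'eodory geodesics is classical \cite{Mo}. The system of Section 3 appears in \cite{MS}, where its entropy is studied. The idea that hyperbolic dynamics gives rise to exact symplectic domains with contact type boundary comes from \cite{Mc,Ge,Mi}, see also \cite{Hu}. In Section 5 we use Smale's ``derived from Anosov'' modification \cite{Sm}, and corrugations in the manner of Nash and Kuiper \cite{Na,Gr}.

Section 2 introduces the lifted problem and its dilations, and derives a criterion for contact type. Section 3 treats a homogeneous example, which is placed inside other manifolds in Section 4. The main theorem is proved in Section 5. In Section 6 we draw consequences for closed orbits and for perturbed systems.

\section{A reformulation in terms of lifted curves}

All data are smooth and all manifolds are connected. We identify $TM$ with $T^*M$ through $p=g(v,\cdot)-\theta$. Then $H=\frac12|v|^2$, and the Hamiltonian vector field $X_H$ generates the Euler-Lagrange flow of $\frac12|v|^2-\theta(v)$, namely
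\begin{equation}
\nabla_tv=\Omega v,\qquad\mbox{where}\quad g(\Omega v,w)=\sigma(v,w).\label{lorentz}
\end{equation}
Moreover $\Theta(X_H)=|v|^2-\theta(v)$. We write $\dot f:=X_Hf$ for $f\in C^\infty(TM)$. The field $X_H$ spans the kernel of $d\Theta$ on $\Sigma_\kappa$, so a primitive of $d\Theta$ is a contact form there exactly when it is nowhere zero on $X_H$. Using the primitive $\Theta+df$, we see that $\Sigma_\kappa$ is of restricted contact type as soon as
\begin{equation}
|v|^2-\theta(v)+\dot f>0\quad\mbox{on}\;\Sigma_\kappa\quad\mbox{for some}\;f\in C^\infty(TM).\label{criterion}
\end{equation}

Let $\tilde M$ be the universal cover. Following \cite{DS}, call a Lipschitz curve $(\gamma,\zeta)$ in $\tilde M\times\R$ {\em admissible} if $\zeta'=\theta(\gamma')$. Let $d(P,P')$ be the infimum of $\ell(\gamma)$ over admissible curves from $P$ to $P'$. The critical value can be read off from the cost of moving vertically.

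\begin{prop}\label{rate}
Suppose that $M$ is closed and $\sigma\not\equiv0$, and let
\[
\lm_*:=\inf\big\{\ell(\gamma)/\mA(\gamma):\;\gamma\;\mbox{is a contractible loop with}\;\mA(\gamma)>0\big\}.
\]
Then $1/\max|\theta|\leq\lm_*<\infty$, and for every $x\in\tilde M$
\[
\lim_{A\to+\infty}\frac{d\big((x,0),(x,A)\big)}{A}=\lm_*=\frac1{\sqrt{2c_u}}.
\]
\end{prop}

\begin{proof}
We have $\mA\leq\ell\max|\theta|$, and near a point where $\sigma\neq0$ there are small loops of positive area. This gives the bounds on $\lm_*$.

Loops in $\tilde M$ project to contractible loops, so $d((x,0),(x,A))\geq\lm_*A$. Conversely, take a loop $\gamma$ in $\tilde M$ of area $A_0>0$. Travel from $x$ to $\gamma$, go around it $\lfloor A/A_0\rfloor$ times and return along the same path. The missing area lies in $[0,A_0]$. It is supplied by one of the loops in a fixed contraction of a loop of area $A_0$ based at $x$. Hence $d((x,0),(x,A))\leq A\,\ell(\gamma)/A_0+O(1)$, and the limit equals $\lm_*$.

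Finally, $\frac12|\gamma'|^2+\kappa\geq\sqrt{2\kappa}\,|\gamma'|$ for $\kappa>0$, with equality at speed $\sqrt{2\kappa}$. So \eqref{action} holds for all contractible loops if and only if $\sqrt{2\kappa}\,\lm_*\geq1$.
\end{proof}

The unit tangent ${\bf t}$ of a trajectory of energy $\kappa$ satisfies $\nabla_s{\bf t}=\lm\,\Omega{\bf t}$, where $s$ is arclength and $\lm=1/\sqrt{2\kappa}$. This is the criticality condition $\delta\ell=\lm\,\delta\mA$. Thus $\kappa<c_u$ means that the multiplier $\lm$ exceeds the vertical rate $\lm_*$. We will test the criticality condition against a variation that rescales the vertical coordinate.

\begin{defn}
A vector field $Y$ is a {\em dilation} of $\theta$ if $i_Y\sigma=\theta$. Its {\em defect} with respect to $g$ is the symmetric tensor $S:=g-\frac12\mL_Yg$, so that
\[
S(v,v)=|v|^2-g(\nabla_vY,v).
\]
\end{defn}

A dilation satisfies $\theta(Y)=0$, $\mL_Y\theta=\theta$ and $\mL_Y\sigma=\sigma$. Hence the flow of $Y+\zeta\partial_\zeta$ takes admissible curves to admissible curves and multiplies heights by $e^t$. By \eqref{lorentz},
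\[
\frac d{dt}g(Y,v)=g(\nabla_vY,v)+\sigma(v,Y)=g(\nabla_vY,v)-\theta(v),
\]
which we rewrite as
\begin{equation}
|v|^2-\theta(v)-\frac d{dt}g(Y,v)=S(v,v).\label{identity}
\end{equation}
On a closed orbit this integrates to $\ell-\lm\mA=\int S({\bf t},{\bf t})\,ds$, which is the relation $\delta\ell=\lm\,\delta\mA$ for the variation $Y$. We also record that, for a function $u$ on $M$,
\begin{equation}
\mbox{the defect of $Y$ with respect to}\;e^{2u}g\;\mbox{is}\quad e^{2u}\big(S-(Yu)\,g\big).\label{conformal}
\end{equation}

\begin{rmrk}
In the homogeneous model of \cite{DS} the metric is $(\lm_1^2p_1^2+\lm_2^2p_2^2)|dp|^2$, and one may take $\theta=\frac12(p_1dp_2-p_2dp_1)$. The field $Y=\frac12p\cdot\nabla$ is then a dilation with $S\equiv0$. On a closed surface, by contrast, a non-closed form has no dilation, since the flow would both preserve $\int|\sigma|$ and multiply it by $e^t$.
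\end{rmrk}

On a closed manifold $S$ cannot be positive definite unless $\theta\equiv0$, because the bounded form $\theta$ is expanded at rate one. However, the velocity of a slow particle turns many times over a short distance, so only an average of $S$ should matter. This motivates the following definition.

\begin{defn}
A dilation is {\em slow} for $g$ if there is a smooth symmetric $2$-tensor $Q$ such that
\begin{equation}
S(v,v)+2Q(\Omega v,v)>0\quad\mbox{for all}\;v\neq0.\label{slow}
\end{equation}
\end{defn}

\begin{prop}\label{slowprop}
If $M$ is closed and $\theta$ has a slow dilation, then $\Sigma_\kappa$ is of restricted contact type for all sufficiently small $\kappa>0$.
\end{prop}

\begin{proof}
By compactness the left side of \eqref{slow} is at least $\delta_0|v|^2$ for some $\delta_0>0$. Put $f:=Q(v,v)-g(Y,v)$. From \eqref{lorentz} and \eqref{identity},
\begin{equation}
|v|^2-\theta(v)+\dot f=S(v,v)+2Q(\Omega v,v)+(\nabla_vQ)(v,v)\geq\delta_0|v|^2-C|v|^3.\label{lowerbd}
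\end{equation}
So \eqref{criterion} holds when $|v|=\sqrt{2\kappa}$ is small.
\end{proof}

In dimension three, slowness can be checked from two numbers. At a point where $\sigma\neq0$, let $e$ be a unit vector spanning $\ker\sigma$ and set
\[
\npar:=g(\nabla_eY,e),\qquad\nper:=\dv_gY-\npar .
\]
These are the rates at which $Y$ stretches length along the magnetic field and area across it.

\begin{lemma}\label{tworates}
Let $Y$ be a compactly supported dilation on a Riemannian $3$-manifold. Suppose that $\npar<1$ and $\nper<2$ wherever $\sigma\neq0$, and that $\nabla Y=0$ wherever $\sigma=0$. Then $Y$ is slow, with a compactly supported $Q$.
\end{lemma}

\begin{proof}
We first solve \eqref{slow} at a single point. If $\sigma=0$ there, then $S=g$ and $Q=0$ works. Otherwise $R_t:=\exp(t\Omega)$ is the group of rotations about $e$, with some period $T$. The average of $S$ over this group is
\[
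\bar S(v,v):=\frac1T\int_0^TS(R_tv,R_tv)\,dt=(1-\npar)\,g(v,e)^2+\tfrac12(2-\nper)\,|v^\perp|^2,
\]
where $v^\perp$ is the part of $v$ orthogonal to $e$. It is positive definite. Put $Q:=\int_0^T(1-t/T)\,S(R_t\cdot,R_t\cdot)\,dt$. Integration by parts gives
\[
2Q(\Omega v,v)=\int_0^T\Big(1-\frac tT\Big)\frac d{dt}S(R_tv,R_tv)\,dt=\bar S(v,v)-S(v,v),
\]
so \eqref{slow} holds at the point. Any smooth extension of this $Q$ satisfies \eqref{slow} nearby. The condition is convex in $Q$ and contains no derivatives of $Q$. We may therefore patch finitely many local solutions covering $\supp Y$ with the solution $Q=0$ on its complement, using a partition of unity.
\end{proof}

\section{The homogeneous case}

Let $\Phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\T^2=\R^2/\Z^2$. Choose linear coordinates on $\R^2$ in which $\Phi(x,y)=(e^\tau x,e^{-\tau}y)$ with $\tau>0$. Let $M_0$ be the quotient of $\T^2\times\R$ by the map $(q,z)\mapsto(\Phi q,z-\tau)$. The forms
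\[
dz,\qquad\theta_0:=e^zdx,\qquad\beta:=e^{-z}dy
\]
descend to a coframe on the closed orientable $3$-manifold $M_0$. Let $g_0$ be the metric for which this coframe is orthonormal, and let $e_0,e_1,e_2$ be the dual frame. We write $v_0,v_1,v_2$ for the corresponding components of a vector $v$. Since $d\theta_0=dz\wedge\theta_0$, the field $e_0=\partial_z$ is a dilation of $\theta_0$. Since $\frac12\mL_{e_0}g_0=\theta_0^2-\beta^2$, its defect is
\begin{equation}
S(v,v)=v_0^2+2v_2^2.\label{soldefect}
\end{equation}

\begin{thm}\label{solthm}
For $n\geq3$, equip $M_0\times\T^{n-3}$ with the form $\theta_0$ and the product of $g_0$ with a flat metric. Then $c_u=\frac12$. Every level $\Sigma_\kappa$ with $\kappa\neq\frac12$ is of restricted contact type, and $\Sigma_{1/2}$ is not of contact type.
\end{thm}

\begin{proof}
We have $|\theta_0|=1$, so $\lm_*\geq1$. In the universal cover of $M_0$ a surface $\{y=\mbox{const}\}$ has the hyperbolic metric $dz^2+e^{2z}dx^2$, and $d\theta_0$ is its area form. A circle of radius $R$ in it has length $2\pi\sinh R$ and encloses area $2\pi(\cosh R-1)$. Letting $R\to\infty$ gives $\lm_*=1$, so $c_u=\frac12$ by Proposition \ref{rate}.

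Let $v''$ be the component of $v$ along the torus. The defect of $e_0$ on the product is $v_0^2+2v_2^2+|v''|^2$. On $\Sigma_\kappa$ it vanishes only on the set
\[
Z:=\{v=\pm\sqrt{2\kappa}\,e_1\}.
\]
The Euler-Lagrange equation for $z$ reads $\dot v_0=v_1^2-v_2^2-v_1$. Hence the function $f_1:=v_0(v_1^2-v_1)$ satisfies
\begin{equation}
\dot f_1=v_1^2(v_1-1)^2\quad\mbox{on}\;Z,\label{onZ}
\end{equation}
which is positive when $\kappa\neq\frac12$. By compactness, $S(v,v)+\e\dot f_1>0$ on $\Sigma_\kappa$ for small $\e>0$. In view of \eqref{identity}, this is \eqref{criterion} with $f=\e f_1-v_0$.

For $\kappa=\frac12$, consider the vectors $v=e_1$ based on one slice $M_0\times\{\mbox{pt}\}$. They form a copy of $M_0$ inside $\Sigma_{1/2}$ on which $p=0$ and $X_H=e_1$. Any primitive of $d\Theta$ on $\Sigma_{1/2}$ restricts to a closed form $\alpha$ on this copy. With $\vol=dz\wedge\theta_0\wedge\beta$ we have $i_{e_1}\vol=d\beta$, and so
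\[
\int_{M_0}\alpha(e_1)\vol=\int_{M_0}\alpha\wedge d\beta=0.
\]
Thus the primitive vanishes on $X_H$ somewhere and is not a contact form.
\end{proof}

\section{Examples with a single exceptional level}

One might suspect that Theorem \ref{solthm} is caused by the fundamental group of $M_0$. In fact the same behavior occurs on spheres.

\begin{thm}\label{alllevels}
Every closed manifold $M$ of dimension $n\geq5$ carries a metric and a $1$-form with $c_u=\frac12$ such that every level $\Sigma_\kappa$ with $\kappa\neq\frac12$ is of restricted contact type, while $\Sigma_{1/2}$ is not of contact type.
\end{thm}

\begin{proof}
Every closed orientable $3$-manifold embeds in $\R^5$ \cite{Hi}. The normal bundle of such an embedding is an oriented plane bundle with zero Euler class \cite[\S11]{MSt}, so it is trivial. We may therefore regard $M_0\times\R^{n-3}$ as an open subset of $M$. Let $\rho=|w|$ for $w\in\R^{n-3}$, and let $g_1:=g_0+|dw|^2$.

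Choose a smooth function $\chi(\rho)$ with values in $[0,1]$ that equals $1$ on $[0,2]$, is positive on $[0,4)$, equals $\exp(-e^{1/(4-\rho)})$ just to the left of $4$, and vanishes on $[4,\infty)$. Choose a smooth function $h(\rho)$ that equals $\rho$ on $[0,2]$, is positive on $(0,4)$, equals
\[
-\chi/\chi'=(4-\rho)^2e^{-1/(4-\rho)}
\]
just to the left of $4$, and vanishes on $[4,\infty)$. The function $a:=1+h\chi'/\chi$ equals $1$ on $[0,2]$ and vanishes just to the left of $4$, and we extend it by zero. Define
\[
\theta:=\chi\,\theta_0,\qquad Y:=a\,e_0-h\,\partial_\rho,
\]
both extended by zero to $M$. Then $i_Yd\theta=(a\chi-h\chi')\theta_0=\theta$, so $Y$ is a dilation.

On $\{\rho\leq2\}$ its defect for $g_1$ is $v_0^2+2v_2^2+2|v''|^2$, where $v''$ is the component along $\R^{n-3}$. The defect is positive definite on $\{\rho\geq4-\e\}$ for some $\e>0$, since $\nabla Y=0$ on $\{\rho\geq4\}$. Take a smooth $\varphi(\rho)$ with $\varphi=0$ on $[0,1]$ and $\varphi'>0$ on $(1,\infty)$. Let $g$ be a metric on $M$ that equals $e^{2k\varphi}g_1$ on $\{\rho\leq5\}$, where $k>0$. By \eqref{conformal}, this change adds $kh\varphi'g_1$ to the defect and multiplies the result by a positive function. Now $h\varphi'$ is positive on $(1,4)$ and bounded away from zero on $[2,4-\e]$. So for large $k$ the defect $S$ for $g$ is positive definite on $M\setminus\{\rho\leq1\}$.

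Consequently $S\geq0$, and on $\Sigma_\kappa$ it vanishes only where $\rho\leq1$ and $v=\pm\sqrt{2\kappa}\,e_1$. Over $\{\rho\leq1\}$ the field $X_H$ is that of the product system. Hence \eqref{onZ} holds on this zero set, once $f_1$ is extended to $TM$ by a cut-off equal to $1$ on $\{\rho\leq2\}$. As before, $f=\e'f_1-g(Y,v)$ with small $\e'>0$ satisfies \eqref{criterion} when $\kappa\neq\frac12$.

Finally, $|\theta|\leq1$ everywhere, and $M_0\times\{0\}$ contains the contractible loops used in Theorem \ref{solthm}. So $c_u=\frac12$. The argument given there for $\Sigma_{1/2}$ applies to this slice without change.
\end{proof}

\section{Contact type at low energy for an arbitrary metric}

We now suppose that the metric is given and that only $\theta$ may be chosen. Here is the plan. Slowness is an open condition and is unaffected by scaling, so a blow-up reduces the problem to finding a compactly supported example in Euclidean space. The essential case is $\R^3$. There we cannot use all of $M_0$, but we can use the complement of a closed orbit of $e_0$. No embedding of this complement is isometric. However, by Lemma \ref{tworates} only two features of the metric matter: the volume form and the length element along the magnetic field. Up to a constant factor, both can be prescribed as accurately as we wish.

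We begin with the lemma that provides this flexibility. It lengthens a given vector field while almost preserving volume, with errors that are small in $C^1$. Norms in the lemma are Euclidean.

\begin{lemma}\label{stretch}
Let $B$ be a nowhere vanishing vector field on an open set $O\subset\R^3$, let $\mu\in C_c^\infty(O)$ and let $\e>0$. There is a diffeomorphism $\psi$ of $\R^3$, equal to the identity outside $\supp\mu$, such that
\begin{equation}
\Big\|\log\frac{|d\psi\,B|}{|B|}-\mu^2\Big\|_{C^1(O)}+\big\|\log\det d\psi\big\|_{C^1(O)}<\e.\label{stretchest}
\end{equation}
\end{lemma}

\begin{proof}
We write $\langle\cdot\rangle$ for the mean over $t\in\R/2\pi\Z$.

\vskip.05in\noindent{\em Step 1: a family of loops.} Let $b=(b_1,b_2,b_3)$ be a unit vector near $b_*:=(1,1,0)/\sqrt2$. For $(\alpha,R)$ near $(0,1)$ put
\[
w(t):=\Big(b_1,\;\sqrt{R^2-b_1^2-(b_3+\alpha\cos t)^2},\;b_3+\alpha\cos t\Big),
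\]
so that $|w|=R$. By the implicit function theorem, the equation $\langle w_2\rangle=b_2$ determines a smooth function $R(b,\alpha)$ with $R(b,0)=1$. It is even in $\alpha$, as one sees by replacing $t$ with $t+\pi$. Expanding the square root gives
\[
\log R=\frac{\alpha^2}4\Big(1+\frac{b_3^2}{b_2^2}\Big)+O(\alpha^4).
\]
Hence $m:=\alpha\sqrt{\alpha^{-2}\log R}$ is smooth and can replace $\alpha$ as a parameter. We obtain a smooth family $w(b,m,t)$ with
\[
|w|=e^{m^2},\qquad w_1=b_1,\qquad\langle w\rangle=b,\qquad w(b,0,t)=b.
\]
There are universal constants $\eta,c>0$ with $c\eta\leq\frac14$ such that this family is defined for $|b-b_*|<2\eta$ and $|m|<2\eta$, and there satisfies $b_1>0$, $w_2>0$ and $|w-b|\leq c\,b_1|m|$.

\vskip.05in\noindent{\em Step 2: one corrugation.} Suppose that $|\mu|\leq\eta$, and that on $\supp\mu$ the direction $b(x):=B(x)/|B(x)|$ stays within $\eta$ of a fixed unit vector. We prove the lemma in this case, together with the bound
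\begin{equation}
|d\psi-I|\leq c\sup|\mu|+\e.\label{turn}
\end{equation}
After a rotation the fixed vector is $b_*$. For $x$ near $\supp\mu$ write $w(x,t)=w(b(x),\mu(x),t)$ and
\[
U(x,t):=\frac1{b_1(x)}\int_0^t\big(w(x,t')-b(x)\big)\,dt'.
\]
This is periodic in $t$, has first component zero, and vanishes where $\mu=0$. We extend it by zero. For a large integer $j$ set
\[
\psi(x):=x+j^{-1}U(x,jx_1)+j^{-2}V(x,jx_1),
\]
where $V=(V_1,V_2,0)$ is a periodic corrector to be chosen. Then $d\psi(x)=D(x,jx_1,1/j)$, with
\[
D(x,t,\delta):=I+\partial_tU\otimes dx_1+\delta\,\big(d_xU+\partial_tV\otimes dx_1\big)+\delta^2d_xV .
\]
The matrix $D_0:=D|_{\delta=0}$ satisfies $D_0b=w$, $\det D_0=1$ and $dx_1\circ D_0^{-1}=dx_1$. Therefore the functions
\[
P_1:=\log\det D,\qquad P_2:=\log|Db|-\mu^2
\]
vanish at $\delta=0$, and
\[
\partial_\delta P_1|_{\delta=0}=E_1+\partial_tV_1,\qquad
\partial_\delta P_2|_{\delta=0}=E_2+\frac{b_1^2}{|w|^2}\,\partial_tV_1+\omega\,\partial_tV_2 .
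\]
Here $E_1:=\mbox{tr}(D_0^{-1}d_xU)$, $E_2:=w\cdot(d_xU\,b)/|w|^2$ and $\omega:=b_1w_2/|w|^2>0$ do not depend on $V$.

We choose $V$ so that both derivatives are independent of $t$. Starting from $V(x,0)=0$, define successively
\[
\partial_tV_1:=\langle E_1\rangle-E_1,\qquad E_3:=E_2+\frac{b_1^2}{|w|^2}\,\partial_tV_1,\qquad
\partial_tV_2:=\frac1\omega\Big(\frac{\langle E_3/\omega\rangle}{\langle1/\omega\rangle}-E_3\Big).
\]
Both $\partial_tV_1$ and $\partial_tV_2$ have mean zero, so $V$ is periodic. It vanishes for $x\notin\supp\mu$. With this choice
\[
P_i(x,t,\delta)=\delta\,P_i^{(1)}(x)+\delta^2P_i^{(2)}(x,t,\delta),\qquad i=1,2,
\]
where the coefficients are smooth, periodic in $t$ and zero for $x\notin\supp\mu$. It follows that $x\mapsto P_i(x,jx_1,1/j)$ is $O(1/j)$ in $C^1$. This gives \eqref{stretchest} for large $j$. Also $|d\psi-I|\leq c\sup|\mu|+O(1/j)$, which gives \eqref{turn}. For large $j$ this bound is less than $\frac12$, so $\psi$ is a diffeomorphism of $\R^3$.

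\vskip.05in\noindent{\em Step 3: composition.} If $\psi=\psi_2\circ\psi_1$ and $B':=(\psi_1)_*B$, then
\[
\log\frac{|d\psi\,B|}{|B|}=\log\frac{|d\psi_1B|}{|B|}+\Big(\log\frac{|d\psi_2B'|}{|B'|}\Big)\circ\psi_1,
\]
and similarly for $\log\det d\psi$. So if $\mu^2=\sum\mu_i^2$ is a finite sum, we can treat the $\mu_i$ one at a time. At each stage we transport $B$ and $\mu_i$ by the diffeomorphism already constructed, and only then choose the new tolerance, so small that the pulled back error is as small as required.

Suppose first that $|\mu|\leq\eta':=\min\{\eta,\eta/(64c)\}$. Using a fine cubical grid, choose finitely many smooth functions $\chi_i$ with $\sum\chi_i^2=1$ on $\supp\mu$, such that each point lies in at most eight of their supports and $b$ varies by at most $\eta/2$ on the support of each $\mu_i:=\chi_i\mu$. We apply Step 2 to the $\mu_i$ in turn, with tolerances at most $c\eta'$. Follow a point $x$ through the successive maps. The direction of the transported field at its image changes only at those stages $i$ for which $x\in\supp\mu_i$. By \eqref{turn} it then changes by at most $4c\eta'$. The total change is at most $32c\eta'\leq\eta/2$, so the hypothesis of Step 2 holds at every stage.

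This proves the lemma for $|\mu|\leq\eta'$ and arbitrary $B$. A general $\mu^2$ is the sum of $k$ copies of $(\mu/\sqrt k)^2$, and $|\mu|/\sqrt k\leq\eta'$ for large $k$.
\end{proof}

Next we build a compactly supported example for an auxiliary metric.

\begin{lemma}\label{model}
There are an open set $N\subset\R^3$, a metric $G$ on $N$, a non-closed $1$-form $\theta$ and a dilation $Y$ of $\theta$, both compactly supported in $N$, such that:
\begin{itemize}
\item[(i)] $Y$ and its first derivatives vanish wherever $\sigma=0$;
\item[(ii)] some nowhere vanishing vector field $B$ on $N$ spans $\ker\sigma$ wherever $\sigma\neq0$;
\item[(iii)] $\npar\leq\frac12$ and $\nper\leq1$ with respect to $G$ wherever $\sigma\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K\subset M_0$ be the closed orbit $\{x=y=0\}$ of $e_0$, and let $N:=M_0\setminus K$. This is the once-punctured torus bundle over the circle with monodromy $\Phi$. It is diffeomorphic to the complement of the figure-eight knot in the $3$-sphere \cite[Chapter 5]{BZ}, hence to an open subset of $\R^3$.

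Near $K$ we use the coordinates $\xi_1=e^zx$, $\xi_2=e^{-z}y$ and $z\in\R/\tau\Z$. In them
\[
e_0=\partial_z+\xi_1\partial_{\xi_1}-\xi_2\partial_{\xi_2},\qquad e_2=\partial_{\xi_2},\qquad\vol_{g_0}=dz\wedge d\xi_1\wedge d\xi_2 .
\]
Fix $\rho_0>0$ so small that these coordinates are valid on $\{|\xi|<4\rho_0\}$. Let $\phi$ be a smooth non-increasing function that equals $1$ on $[0,4\rho_0^2]$ and $0$ on $[9\rho_0^2,\infty)$. We make $K$ repelling by passing to
\[
Y_1:=e_0+\tfrac32\,\xi_2\,\phi(|\xi|^2)\,e_2 .
\]
Since $e_2$ spans $\ker d\theta_0$, this is again a dilation of $\theta_0$. With respect to $g_0$ it satisfies
\begin{equation}
\npar=g_0([e_2,Y_1],e_2)=-1+\tfrac32\phi+3\xi_2^2\phi'\leq\tfrac12,\qquad\nper=1,\label{corerates}
\end{equation}
because $\dv Y_1=1+\npar$. Away from the coordinate neighborhood the same holds with $\phi=0$.

On $\{|\xi|\leq2\rho_0\}$ we have $Y_1=\partial_z+\xi_1\partial_{\xi_1}+\frac12\xi_2\partial_{\xi_2}$. The backward flow from the torus $\mathcal T:=\{|\xi|=\rho_0\}$ identifies $\{0<|\xi|\leq\rho_0\}$ with the collar $(-\infty,0]\times\mathcal T$. If $r$ denotes the first coordinate, then $Y_1=\partial_r$. From $\theta_0(Y_1)=0$ and $\mL_{Y_1}\theta_0=\theta_0$ we get $\theta_0=e^r\vartheta$ for a $1$-form $\vartheta$ on $\mathcal T$. It has no zeros, since $\theta_0$ has none.

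Choose a smooth function $\chi(r)$ that vanishes for $r\leq-3$, has $\chi'>0$ for $r>-3$, equals $\exp(-e^{1/(r+3)})$ just to the right of $-3$, and equals $e^r$ on $[-1,0]$. The function $h:=\chi/\chi'$ is positive for $r>-3$ and equals $1$ on $[-1,0]$. Near $-3$ it equals $(r+3)^2e^{-1/(r+3)}$, so it extends smoothly by zero. Define
\[
\theta:=\chi(r)\,\vartheta,\qquad Y:=h(r)\,\partial_r
\]
on the collar, and $\theta:=\theta_0$, $Y:=Y_1$ on the rest of $N$. Both have compact support. On the collar
\[
\sigma=\chi'\,(dr\wedge\vartheta+h\,d\vartheta),
\]
so $i_Y\sigma=\theta$. The form in parentheses has no zeros. Thus $\{\sigma=0\}=\{r\leq-3\}$, which gives (i). The form $e^r(dr\wedge\vartheta+h\,d\vartheta)$ agrees with $d\theta_0$ for $-1\leq r\leq0$, so the two define a nowhere vanishing $2$-form $\hat\sigma$ on $N$. Defining $B$ by $i_B\vol_{g_0}=\hat\sigma$ gives (ii).

With respect to $g_0$, the inequalities (iii) hold off $\{r<-1\}$ by \eqref{corerates}. By (i) they also hold on $\{-3<r\leq-3+\e\}$ for some $\e>0$. Let $\varphi(r)$ be smooth, with $\varphi'>0$ for $r<-\frac12$ and $\varphi=0$ for $r\geq-\frac12$, and extend it by zero to $N$. Passing to $G:=e^{-2k\varphi}g_0$ lowers $\npar$ by $kh\varphi'\geq0$ and $\nper$ by $2kh\varphi'$. Since $h\varphi'$ is bounded away from zero on $[-3+\e,-1]$, we obtain (iii) for large $k$.
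\end{proof}

\begin{prop}\label{euclid}
For every $n\geq3$ there are compactly supported $\theta$, $Y$ and $Q$ on $\R^n$ such that $d\theta\not\equiv0$, $Y$ is a dilation of $\theta$, and \eqref{slow} holds for the Euclidean metric.
\end{prop}

\begin{proof}
Let first $n=3$. Take the data of Lemma \ref{model}, and let $\mathcal C\subset N$ be a compact set containing the supports of $\theta$ and $Y$. Where $\sigma\neq0$ we have
\[
i_{[Y,B]}\sigma=\mL_Yi_B\sigma-i_B\mL_Y\sigma=0,
\]
so $[B,Y]=\varkappa B$ for a function $\varkappa$. For any metric $g$ this gives $\npar^g=Y\log|B|_g+\varkappa$. Hence
\begin{equation}
\npar^g-\npar^G=Y\log\frac{|B|_g}{|B|_G},\qquad\dv_gY-\dv_GY=Y\log\frac{\vol_g}{\vol_G}.\label{compare}
\end{equation}

Let $J$ be a positive smooth function on $\R^3$ that equals $1$ outside a compact set and equals the Euclidean density of $\vol_G$ near $\mathcal C$. The map
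\[
x\mapsto\Big(\int_0^{x_1}J(t,x_2,x_3)\,dt,\;x_2,\;x_3\Big)
\]
is a diffeomorphism of $\R^3$ with Jacobian $J$. After transporting all the data by it, we may assume that $\vol_G$ is the Euclidean volume near $\mathcal C$.

Choose a constant $\Lambda$ with $\Lambda|B|_G>|B|$ on $\mathcal C$, and then $\mu\in C_c^\infty(N)$ with $\mu^2=\log(\Lambda|B|_G/|B|)$ near $\mathcal C$. Let $\psi$ be given by Lemma \ref{stretch}, and let $g$ be the pull-back of the Euclidean metric by $\psi$. By \eqref{stretchest}, both right-hand sides in \eqref{compare} are at most $\e\max|Y|$ in absolute value. So for small $\e$ we have $\npar^g<1$ and $\nper^g<2$ wherever $\sigma\neq0$. Now push $\theta$ and $Y$ forward by $\psi$ and extend them by zero. By Lemma \ref{model}(i), all the hypotheses of Lemma \ref{tworates} hold for the Euclidean metric. This settles the case $n=3$.

Let now $n>3$. Keep the data $\theta,Y,Q$ just found on $\R^3$, and fix $\delta_0\in(0,1]$ such that the left side of \eqref{slow} is at least $\delta_0|v|^2$. Write points of $\R^3\times\R^{n-3}$ as $(x,w)$ and vectors as $v=(v',v'')$, and let $\rho=|w|$. For $1\leq\rho<4$ put
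\[
\chi:=\exp\big(-k\,e^{1/(4-\rho)}\big),\qquad h:=k^{-1}(4-\rho)^2e^{-1/(4-\rho)},
\]
and let both vanish for $\rho\geq4$. Then $-h\chi'=\chi$. Fix $k$ so large that $|h'|\leq\frac12$, and extend $\chi$ smoothly and positively over $\{\rho<1\}$. Let $a(\rho)$ be smooth and non-increasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The field $W:=-(1-a)h\,\partial_\rho$ on $\R^{n-3}$ is supported in $\{2\leq\rho\leq4\}$ and satisfies $W\chi=(1-a)\chi$. Its differential is symmetric, with eigenvalues among
\[
a'h-(1-a)h'\leq\tfrac12\quad\mbox{and}\quad-(1-a)h/\rho\leq0.
\]

Take $\phi\in C_c^\infty(\R^3)$ with values in $[0,1]$ and equal to $1$ near the origin. For large $R$ define
\begin{align*}
\theta_R&:=\chi(w/R)\,\theta,\qquad\qquad Q_R:=\frac a\chi(w/R)\,Q,\\
Y_R&:=a(w/R)\,Y+\phi(x/R^2)\,R\,W(w/R).
\end{align*}
These are smooth and compactly supported. For large $R$ we have $\phi(x/R^2)=1$ on $\supp\theta$. Using $\theta(Y)=0$ we then find
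\[
i_{Y_R}d\theta_R=\big(a\chi+(1-a)\chi\big)\theta=\theta_R .
\]
Up to errors that are uniformly $O(1/R)$, the differential of $Y_R$ is block diagonal with blocks $a\,dY$ and $\phi\,dW$. Likewise the operator $\Omega_R$ associated with $d\theta_R$ has blocks $\chi\Omega$ and $0$. Since $a/\chi$ is bounded, the left side of \eqref{slow} for the new data is at least
\[
(1-a+a\delta_0)|v'|^2+\tfrac12|v''|^2-O(1/R)\,|v|^2 .
\]
This is positive for $v\neq0$ when $R$ is large.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq3$, and let $\mathcal U\subset M$ be a non-empty open set. There are a $1$-form $\theta$ supported in $\mathcal U$ and a number $\kappa_0$ with $0<\kappa_0<c_u$ such that $\Sigma_\kappa$ is of restricted contact type for every $\kappa\in(0,\kappa_0]$.
\end{thm}

\begin{proof}
Take $\theta,Y,Q$ from Proposition \ref{euclid}, and a closed ball $\mathcal B\subset\R^n$ containing their supports in its interior. Fix $x_0\in\mathcal U$, identify $T_{x_0}M$ isometrically with $\R^n$, and let $\iota_\e(x):=\exp_{x_0}(\e x)$. For small $\e$ this embeds $\mathcal B$ in $\mathcal U$. As $\e\to0$, the metrics $\e^{-2}\iota_\e^*g$ converge to the Euclidean metric in $C^1(\mathcal B)$. The tensors $S$ and $\Omega$ depend only on the metric and its first derivatives, so \eqref{slow} holds on $\mathcal B$ for $\e^{-2}\iota_\e^*g$ when $\e$ is small.

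Multiplying a metric by $\e^2$ multiplies $S$ by $\e^2$ and $\Omega$ by $\e^{-2}$. Hence \eqref{slow} holds for $\iota_\e^*g$ with $\e^4Q$ in place of $Q$. Push $\theta$, $Y$ and $\e^4Q$ forward by $\iota_\e$ and extend them by zero. Outside $\iota_\e(\mathcal B)$ we have $S=g$, so we have obtained a slow dilation of a non-closed form on $M$. Now $c_u>0$ by Proposition \ref{rate}, and Proposition \ref{slowprop} provides $\kappa_0$.
\end{proof}

\section{Application to closed orbits and to nearby systems}

On a closed oriented surface, every level below $c_u$ carries a closed orbit for which the action in \eqref{action} is negative \cite{Ta,CMP}. Since the action of a closed orbit equals $\lm^{-1}(\ell-\lm\mA)$, this means that $\ell<\lm\mA$. In any dimension there are contractible loops with $\ell<\lm\mA$ whenever $\lm>\lm_*$. We show that from dimension three on, no such loop need be an orbit.

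\begin{cor}
For the systems of Theorem \ref{main} there is $\delta>0$ such that every closed orbit $\gamma$ of sufficiently small energy $\kappa=1/(2\lm^2)$ satisfies
\[
\lm\,\mA(\gamma)\leq(1-\delta)\,\ell(\gamma).
\]
In particular all these orbits have positive action.
\end{cor}

\begin{proof}
For small $\kappa$ the right side of \eqref{lowerbd} is at least $\frac12\delta_0|v|^2$. Integrating over one period gives $\lm^{-1}\ell-\mA\geq\frac12\delta_0\lm^{-1}\ell$.
\end{proof}

The forms we have constructed are very special, since they satisfy $\theta\wedge d\theta=0$. Nevertheless, the conjecture cannot be saved by assuming that the system is generic or real-analytic.

\begin{cor}
Let $(M,g)$ be a closed Riemannian manifold of dimension at least three, and let $\kappa>0$. There is a $1$-form $\theta$ such that, for every pair $(g',\theta')$ sufficiently $C^1$-close to $(g,\theta)$, we have $\kappa<c_u$ and $\Sigma_\kappa$ is of restricted contact type. In particular, for $n\geq3$ there are counterexamples with polynomial $\theta$ on the round $n$-sphere, and with trigonometric polynomial $\theta$ on any flat $n$-torus.
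\end{cor}

\begin{proof}
For $t>0$, replacing $\theta$ by $t\theta$ multiplies $c_u$ by $t^2$. The map $p\mapsto tp$ multiplies $\Theta$ by $t$ and takes each old level to the new level with $t^2$ times its energy. So by Theorem \ref{main} we can find $\theta$ with $\kappa<c_u$, and a primitive $\alpha$ of $d\Theta$ on $T^*M$ such that $\alpha(X_H)\neq0$ on $\Sigma_\kappa$.

For a $C^1$-close pair, the new level lies in a small neighborhood of $\Sigma_\kappa$, and the new Hamiltonian vector field is uniformly close to $X_H$ there. So the same $\alpha$ works. The inequality $\kappa<c_u$ also persists, since it is witnessed by a single contractible loop violating \eqref{action}. The last assertion follows because forms of the stated kinds are $C^1$-dense.
\end{proof}

We do not know which closed manifolds of dimension three or four, beyond those of Theorem \ref{solthm}, carry a system with $c_u>0$ for which {\em every} level below $c_u$ is of contact type.

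\end{document}
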